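\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[2]{\lVert#2\rVert_{#1}}
\newcommand{\tail}[2]{#1_{\overline{[#2]}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\E}{\mathbb{E}}
\def\R{\mathbb{R}}
\def\eps{\epsilon}

\title{Tight Bounds for $(1+\eps)$-approximate Sparse Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sparse recovery scheme draws a random matrix $A\in\R^{m\times n}$
and, for any fixed $x\in\R^n$, uses $Ax$ to find with probability at
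least $2/3$ a vector $\hat x$ with
\[
  \norm{p}{\hat x-x}\le(1+\eps)\min_{k\text{-sparse }x'}\norm{p}{x-x'}.
\]
Price and Woodruff determined the optimal $m$ for $p=1$ up to
polylogarithmic factors. We determine it up to a constant factor, for
every fixed $p\in(0,2]$ and all $n$, $k$ and $\eps\in[0,1]$. For $p=1$
and $n\ge k/\eps^2$ the answer is
$\Theta(\frac{1}{\sqrt\eps}k\log(en/k))$, which improves both the best
upper bound and the best lower bound. Below a threshold value of $\eps$
the complexity stops growing: for $p=1$, approximation factor exactly
$1$ takes $\Theta((k^2n\log(en/k))^{1/3})$ measurements.

The lower bound rests on an analogue of the Shannon--Hartley theorem for
noise that is approximately sparse. We also obtain tight bounds for
$k$-sparse output in $\ell_1$ and $\ell_2$, and prove a conjecture of
Kunsch and Wnuk on the randomized approximation of $\ell_p$ balls.
\end{abstract}

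\section{Introduction}

A vector that is close to having only $k$ non-zero coordinates can be
approximated from few linear measurements. This paper asks how the number
of measurements depends on the quality of the approximation. A
\emph{$(1+\eps)$-approximate $\ell_p/\ell_p$ recovery scheme} with
\emph{failure probability $\delta$} is a distribution over matrices
$A\in\R^{m\times n}$, together with a decoder that maps $A$ and $Ax$ to a
vector $\hat x$. For each $x\in\R^n$ it must achieve
\begin{equation}\label{eq:lplp}
  \norm{p}{\hat x-x}\le(1+\eps)\min_{k\text{-sparse }x'}\norm{p}{x-x'}
\end{equation}
with probability at least $1-\delta$. The output need not be $k$-sparse
unless we say so. Throughout the paper $\delta$ is a constant and
\[
  L=\log(en/k).
\]

For constant $\eps$ and $p\in\{1,2\}$, the optimal $m$ is
$\Theta(kL)$~\cite{CRT06,GLPS,DIPW}. Price and Woodruff~\cite{PW11}
studied the dependence on $\eps$. For $p=2$ they showed that the
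$O(kL/\eps)$ bound of~\cite{GLPS} is optimal when
$\eps>\sqrt{k\log n/n}$. For $p=1$ they discovered that the dependence is
only about $1/\sqrt\eps$, by proving
\[
  \Omega\Big(\frac{k}{\sqrt\eps\,\log^2(k/\eps)}\Big)\le m\le
  O\Big(\frac{\log^3(1/\eps)}{\sqrt\eps}\,k\log n\Big).
\]
They later removed one logarithm from the denominator~\cite{PW13}. These
bounds do not say whether $\log(n/k)$ must multiply $1/\sqrt\eps$, or
whether any factor of $\log(1/\eps)$ is needed.

\begin{figure}[t]
\begin{center}\small
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|l|l|l|l|l|}
\hline
Output & & Earlier lower bound & Earlier upper bound & This paper\\
\hline
Arbitrary & $\ell_1$ &
 $\Omega(kL+\frac{k}{\sqrt\eps\log(k/\eps)})$ &
 $O(\frac{\log^3(1/\eps)}{\sqrt\eps}k\log n)$ &
 $\Theta(\frac{1}{\sqrt\eps}kL)$\\
 & $\ell_p$, $p<2$ &
 $\Omega(\frac{k}{\eps^{p/2}\log^2(k/\eps)})$ &
 $\frac{k}{\eps^{p/2}}\,\mathrm{polylog}(n/\eps)$ &
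 $\Theta(\frac{1}{\eps^{p/2}}kL)$\\
\hline
$k$-sparse & $\ell_1$ &
 $\Omega(kL+\frac k\eps\log\frac1\eps)$ &
 $O(\frac k\eps\log n)$ &
 $\Theta(\frac1\eps kL)$\\
 & $\ell_2$ &
 $\Omega(\frac1\eps kL+\frac{k}{\eps^2})$ &
 $O(\frac k\eps\log n+\frac{k}{\eps^2}\log\frac k\eps)$ &
 $\Theta(\frac1\eps kL+\frac{k}{\eps^2})$\\
\hline
\end{tabular}
\end{center}
\caption{Bounds for small constant $\delta$, when $n/k$ is at least a
suitable polynomial in $1/\eps$. Row by row, the earlier bounds are
from~\cite{DIPW,PW11,PW13}, \cite{NSWZ}, \cite{DIPW,PW11,CM04}
and~\cite{PW11,MMM}.}\label{fig:results}
\end{figure}

\paragraph{Our results}
We find the measurement complexity for all values of the parameters.
Define
\[
  \eps_0=(k/n)^{\frac{2}{p+2}}L^{\frac{p}{p+2}}\le1,
  \qquad
  M=\begin{cases}
   k\,(L/\eps)^{p/2}\,\big(\log(e\eps/\eps_0)\big)^{1-p/2}
      &\text{if }\eps_0\le\eps\le1,\\[3pt]
   k\,(nL/k)^{\frac{p}{p+2}} &\text{if }0\le\eps\le\eps_0.
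  \end{cases}
\]
The two expressions agree at $\eps=\eps_0$.

\begin{theorem}\label{thm:main}
Fix $p\in(0,2]$ and $\delta\in(0,1/3]$. For all $1\le k\le n$ and
$0\le\eps\le1$, the least number of measurements of a
$(1+\eps)$-approximate $\ell_p/\ell_p$ recovery scheme with failure
probability $\delta$ is $\Theta(M)$.
\end{theorem}

If $\eps\ge(k/n)^{2/(p+2)-\gamma}$ for a constant $\gamma>0$, then
$M=\Theta(kL/\eps^{p/2})$. So $\log(n/k)$ does multiply the dependence on
$\eps$, and no factor of $\log(1/\eps)$ is needed. At the other extreme,
$\eps=0$ asks for an output at least as good as the best $k$-sparse
approximation. This takes $\Theta((k^2nL)^{1/3})$ measurements in $\ell_1$
and $\Theta(\sqrt{knL})$ in $\ell_2$.

The same tools close the gaps left in~\cite{PW11} for $k$-sparse output,
by a new lower bound in $\ell_1$ and a new upper bound in $\ell_2$; see
Figure~\ref{fig:results}. Our decoders run in polynomial time. We do not
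optimize the dependence on $\delta$, and the $\ell_1$ scheme
of~\cite{PW11} has a smaller failure probability than we prove for ours.

\paragraph{Related work}
The case $p=2$, $\eps>\sqrt{k\log n/n}$ of Theorem~\ref{thm:main} is due
to~\cite{GLPS,PW11}. Nakos, Shi, Woodruff and Zhang~\cite{NSWZ} extended
the $\ell_1$ results of~\cite{PW11} to $0<p<2$, again up to
polylogarithmic factors. That paper and~\cite{PW13} also treat adaptive
measurements, which we do not. For $k$-sparse output in $\ell_2$, the
closest upper bound is that of Mai et al.~\cite{MMM}. For the related
heavy hitters problem, Jowhari, Sa\u{g}lam and Tardos~\cite{JST} proved
tight lower bounds on the number of bits.

Kunsch and Wnuk~\cite{KW26} recently determined the error of non-adaptive
randomized approximation on the unit ball of $\ell_p^n$ for $p\ge2$, using
Gaussian noise. They conjectured that the upper bounds of~\cite{KW24} are
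also optimal for $1\le p<2$. Section~\ref{sec:balls} proves this in their
regime $m\le n^\alpha$.

\paragraph{Our techniques}
The upper bound builds on the idea of~\cite{PW11} that errors on the large
coordinates can be paid for by recovering small coordinates from
subsamples. Their scheme gives each sampling rate a sketch of the same
size. We let the sizes decrease geometrically. This works because a tail
made of fewer, larger entries can pay the same debt with fewer recovered
coordinates. We also accept an estimate only if it exceeds a threshold, so
the sampling rates that do not help do almost no harm.

The lower bound uses a dichotomy from~\cite{PW11}: given a signal plus
noise, the decoder must either locate the signal or recover part of the
noise. For $p=1$, the earlier proofs count bits and then convert bits to
measurements, which loses a logarithm. For $p=2$ there is no such loss,
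because the Shannon--Hartley theorem bounds the information in a real
measurement. But Gaussian noise is spread over all $n$ coordinates, and
its $\ell_1$ norm is too large for our purposes.

We use the noise $W=\sum_{j\ge0}2^{-j}Z^j$, where each $Z^j$ has a Poisson
number of random $\pm1$ entries, $d$ on average. It has two useful
properties. First, $W$ is \emph{self-similar}, and this implies that a
measurement reveals at most one bit per layer. Stacking instances at
geometric scales comes from Do Ba et al.~\cite{DIPW}, and the bound itself
is a form of the projection entropy formula of Feng and Hu~\cite{FH}.
Second, $W$ is \emph{infinitely divisible}. A signal of amplitude $B$
plus noise is therefore a sum of $B$ conditionally independent copies of a
signal of amplitude $1$ plus sparser noise, much as in reductions from
multiparty disjointness~\cite{BJKS04}. In each copy the signal looks like
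part of the noise. Together these show that a measurement carries
$O(kB^2/d)$ bits about a $k$-sparse signal, which is the order of the
signal-to-noise ratio. We then show that $m$ measurements can remove only
$O(m/\log(n/d))$ from $\norm{p}{W}^p$. Balancing the two bounds gives $M$.

\section{Preliminaries}

\paragraph{Notation}
Let $[n]=\{1,\dots,n\}$. For $S\subseteq[n]$, the vector $x_S$ agrees with
$x$ on $S$ and vanishes on $\overline S=[n]\setminus S$. We write
$y_+=\max(y,0)$. Logarithms are natural and decoders are measurable.
Constants may depend on $p$, on $\delta$, and on any other parameter that
is declared fixed.

\paragraph{Parameters}
For $\eps\in[\eps_0,1]$, both halves of Theorem~\ref{thm:main} use
\[
  J=\log(e\eps/\eps_0),\qquad \beta=\sqrt{\frac{L}{\eps J}},\qquad
  q=k\beta^p,\qquad D=q/\eps,
\]
so that $M=qJ=DL/\beta^2$. The hardest inputs have about $k$ entries of
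size $\beta$ and $D$ entries of size $1$.

\begin{lemma}\label{lem:param}
For $\eps\in[\eps_0,1]$ we have
(a) $\beta\ge\eps^{-1/2}\ge1$;
(b) $e^{J-1}\le n/D\le e^{3J}$, and $D=n$ if $\eps=\eps_0$;
(c) $\eps\beta^{2-p/2}=O(1)$ and $kL=O(M)$.
\end{lemma}
\begin{proof}
Since $1/\eps_0\le n/k$ we have $1\le J\le L$, which gives (a). Part (b)
follows from $n/D=(\eps/\eps_0)^{1+p/2}J^{p/2}$ and $\eps/\eps_0=e^{J-1}$.
For (c), the bound $1/\eps_0\ge(n/(kL))^{1/2}$ gives
\[
  J+\log(1/\eps)=\log(e/\eps_0)\ge1+(L-1-\log L)/2\ge L/4.
\]
Hence $L/J\le4(1+2\log\beta)=O(\beta^{p/2})$. Now use
$\eps\beta^{2-p/2}=(L/J)\beta^{-p/2}$ and $kL/M=(L/J)\beta^{-p}$.
\end{proof}

\paragraph{Information theory}
Besides the chain rule and data processing, we use the following standard
facts; see~\cite{PoWu}.
\begin{itemize}
\item[(I1)] If $U_1,\dots,U_s$ are independent, then
$\sum_iI(U_i;Y)\le I(U_1,\dots,U_s;Y)$. If $Y_1,\dots,Y_s$ are independent
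given $U$, then $I(U;Y_1,\dots,Y_s)\le\sum_iI(U;Y_i)$.
\item[(I2)] Mutual information is lower semicontinuous under weak
convergence of the joint distribution.
\item[(I3)] (Donsker--Varadhan.) If $F\ge0$ and $\E e^{F(U,y)}\le2$ for
every fixed $y$, then $\E F(U,Y)\le I(U;Y)+\log2$.
\item[(I4)] The Hellinger distance
$\Hel(P,Q)=(\int(\sqrt{dP}-\sqrt{dQ})^2)^{1/2}$ is a metric, and
$\Hel(P,Q)^2\le\mathrm{KL}(P\|Q)$.
\end{itemize}

\section{Upper bounds}

In the analysis we label the coordinates so that
$\abs{x_1}\ge\dots\ge\abs{x_n}$. The minimum in~\eqref{eq:lplp} is then
$\norm{p}{\tail xk}$. It suffices to achieve failure probability
$O(\delta)$.

\paragraph{Coarse recovery and estimation}
Each of our schemes first finds a coarse approximation $x'$ and then
estimates coordinates of $r=x-x'$. This is non-adaptive, since the decoder
can compute $Gr=Gx-Gx'$ for any measurement matrix $G$.

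\begin{lemma}[\cite{GLPS}]\label{lem:coarse}
For $s\le n$, one can use $O(s\log(en/s))$ measurements to find an
$s$-sparse $x'$ such that, with probability $1-\delta$,
$\norm{2}{x-x'}^2\le C_0\norm{2}{\tail xs}^2$. Here $C_0=169$.
\end{lemma}
\begin{proof}
Let $T=\norm{2}{\tail xs}$. Theorem~1 of~\cite{GLPS} gives $\ell_2$ error
at most $2T$ with probability $3/4$ from $O(s\log(en/s))$ measurements.
Among $O(\log(1/\delta))$ independent runs, a majority succeed with
probability $1-\delta$. Select the output that is the center of the
smallest ball containing a majority of the outputs. That ball has radius
at most $4T$, so the selected output has error at most $6T$. Keeping its
$s$ largest entries moves it by at most $7T$.
\end{proof}

\begin{lemma}\label{lem:estimate}
Let $R\ge1$ and $w>0$. Let $G$ be a standard Gaussian matrix with
$m\ge CR(1+w)$ rows, for a large constant $C$, and let $y^*=G^TGy/m$. For
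each $i$, the error $\zeta=y^*_i-y_i$ has
$\E\zeta^2\le2\norm{2}{y}^2/m$. If $t>0$ and $\norm{2}{y}^2\le wt^2$, then
for all $p\in(0,2]$,
\[
  \E\big[\abs{\zeta}^p\,\one_{\abs\zeta>t}\big]\le t^pe^{-R}.
\]
\end{lemma}
\begin{proof}
The error is the average of $m$ independent copies of
$g_i\langle g,y\rangle-y_i$, for a standard Gaussian vector $g$. This
variable has mean zero, variance $\norm{2}{y}^2+y_i^2$, and subexponential
norm $O(\norm{2}{y})$. For $s\ge1$, Bernstein's inequality gives
$\Pr[\abs\zeta>st]\le2e^{-cm\min(s^2/w,\,s/\sqrt w)}\le2e^{-cCRs}$.
Integrating proves the last claim for $p=2$, and this implies it for
smaller $p$.
\end{proof}

\subsection{Non-sparse $\ell_p$}

\begin{theorem}\label{thm:upper}
For $\eps\in[\eps_0,1]$ there is a $(1+\eps)$-approximate $\ell_p/\ell_p$
recovery scheme with $O(M)$ measurements and failure probability $\delta$.
For $\eps=\eps_0$ the scheme is in fact $1$-approximate.
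\end{theorem}

To motivate the parameters, scale $x$ so that its tail has squared
$\ell_2$ norm $D$. With $O(M)$ measurements we can estimate the large
coordinates to within a small multiple of $\beta$. This adds a small
multiple of $q$ to the $p$th power of the error. If the tail entries are
at most $1$, then the tail has $\ell_p^p$ mass at least $D=q/\eps$, and
the loss is acceptable. If instead they have size $2^j$, we can cancel the
loss by recovering $q2^{-jp}$ of them. These numbers have a convergent
sum, with enough room to handle tails that mix many sizes.

\paragraph{The scheme}
Assume $2k\le n$, since otherwise we can measure all of $x$. By
Lemma~\ref{lem:param} there is a constant $\kappa\in(0,1]$ with
$\kappa\eps\beta^{2-p/2}\le1$. Let $C_1=256C_0$ and $C_2=64+32/\delta$,
and let $\eta\in(0,1)$ be a small constant chosen below.
\begin{enumerate}
\item Apply Lemma~\ref{lem:coarse} with $s=2k$, and let $r=x-x'$. From
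$O(1)$ Gaussian measurements, find a number $\hat E$ that is within a
factor $2$ of $\norm{2}{r}^2$ with probability $1-\delta$. If $\hat E=0$,
output $x'$. Otherwise set
\[
  t^2=\frac{\hat E}{128C_0D},\qquad \mu=\eta\beta t,\qquad
  \tau=\mu/C_2^{1/p}.
\]
\item The \emph{main level} contains every coordinate and has threshold
$\tau$. It estimates $r$ by Lemma~\ref{lem:estimate}, with $R=L$ and
$w=C_1C_2^{2/p}D/(\eta\beta)^2$.
\item For each integer $j\ge0$ with $2^j\le\eta\beta$, \emph{level $j$}
has threshold $t_j=2^jt$. It contains a set $T_j$ that includes each
coordinate independently with probability
$\rho_j=\kappa\eps2^{j(2-p/2)}\le1$. It estimates $r_{T_j}$ by
Lemma~\ref{lem:estimate}, with
\[
  w_j=\frac{2C_1}{\delta}(j+1)^22^{-jp/2}q,\qquad
  R_j=3J+3(j+1)+\log(C_2/\eta^p).
\]
\item For each $i$, scan the levels that contain $i$, starting with the
main level. Let $\hat r_i$ be the first estimate whose magnitude is at
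least three times the threshold of its level, or $0$ if there is none.
Output $\hat x=x'+\hat r$.
\end{enumerate}

All the random choices are independent, and none of the matrices depends
on $t$. Step 1 uses $O(kL)=O(M)$ measurements, and the main level uses
$O(L+DL/\beta^2)=O(M)$. Since $q\ge2^{jp}$ we have $w_j\ge1$, so the other
levels use $O(\sum_jw_jR_j)=O(qJ)=O(M)$ in total.

\paragraph{Analysis}
Let $E=\norm{2}{\tail{x}{2k}}^2$. Fix a successful outcome of Step 1. If
$\hat E=0$ then $x'=x$, so assume $t>0$. We have
\begin{equation}\label{eq:scale}
  64Dt^2\le E,\qquad \norm{2}{r}^2\le C_1Dt^2,\qquad
  C_2k\tau^p=k\mu^p=\eta^pqt^p.
\end{equation}
Call an estimate \emph{bad} if its error exceeds the threshold of its
level. Let $b_i$ be the sum of the $p$th powers of the errors of the bad
estimates of $r_i$, over the levels that contain $i$.

\begin{claim}\label{claim:bad}
With probability $1-2\delta$, we have $\sum_ib_i\le2k\tau^p/\delta$.
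\end{claim}
\begin{proof}
By~\eqref{eq:scale} the main level has $\norm{2}{r}^2\le w\tau^2$. Also
$\E\norm{2}{r_{T_j}}^2\le\rho_jC_1Dt^2\le C_12^{-jp/2}qt_j^2$. Let
$\mathcal G$ be the event that $\norm{2}{r_{T_j}}^2\le w_jt_j^2$ for all
$j$. By Markov's inequality it fails with probability at most
$\sum_j\delta/(2(j+1)^2)\le\delta$. Lemma~\ref{lem:param} gives
$\eps n=qn/D\le qe^{3J}$, so by Lemma~\ref{lem:estimate},
\[
  \E\Big[\one_{\mathcal G}\sum_ib_i\Big]
  \le n\tau^pe^{-L}+\sum_j\rho_jn\,t_j^pe^{-R_j}
  \le k\tau^p+\frac{\eta^pqt^p}{C_2}\sum_{j\ge0}8^je^{-3(j+1)}
  \le2k\tau^p.
\]
Now apply Markov's inequality again.
\end{proof}

\begin{claim}\label{claim:coord}
Let $\zeta_i=\abs{\hat r_i-r_i}$. Then
$\zeta_i^p\le\min(\abs{r_i}^p,16\tau^p)+16b_i$. If $i\in T_j$ and
$\abs{r_i}\ge4t_j$ for some $j$, then also
$\zeta_i^p\le2^{-p}\abs{r_i}^p+16b_i$.
\end{claim}
\begin{proof}
Consider a level that contains $i$ and has threshold $\theta$.
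\begin{itemize}
\item[(i)] If it supplies $\hat r_i$, then either the estimate is bad and
$\zeta_i^p\le b_i$, or $\zeta_i\le\theta\le\abs{r_i}/2$.
\item[(ii)] If its estimate has magnitude below $3\theta$ while
$\abs{r_i}\ge4\theta$, then its error exceeds $\abs{r_i}/4\ge\theta$.
Hence $\abs{r_i}^p\le16b_i$.
\end{itemize}
If no level supplies $\hat r_i$ then $\zeta_i=\abs{r_i}$. So (i) shows
that $\zeta_i^p\le\max(\abs{r_i}^p,b_i)$ in all cases. If the main level
supplies $\hat r_i$, then $\zeta_i^p\le\max(\tau^p,b_i)$ by (i). If it
does not, then $\abs{r_i}^p\le16\max(\tau^p,b_i)$ by (ii). This proves the
first bound. The second follows from (i) if some level supplies
$\hat r_i$, and otherwise from (ii) applied to level $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $H=\supp(x')\cup[2k]$. Then $\abs H\le4k$, and $r_i=x_i$ outside $H$.
Let $Q$ be the set of $i\notin H$ such that $i\in T_j$ and
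$\abs{x_i}\ge4t_j$ for some $j$. Sum Claim~\ref{claim:coord} over all $i$,
using the bound $16\tau^p$ on $H$. Together with Claim~\ref{claim:bad} and
the choice of $C_2$, this gives
\begin{equation}\label{eq:balance}
  \norm{p}{\hat x-x}^p-\norm{p}{\tail xk}^p
  \le k\mu^p-k\abs{x_{2k}}^p-(1-2^{-p})\norm{p}{x_Q}^p.
\end{equation}
There are three cases, determined by $x$ and the outcome of Step 1.

\emph{Case 1: $\abs{x_{2k}}\ge\mu$.} The right side of~\eqref{eq:balance}
is at most $0$.

\emph{Case 2: the coordinates $i>2k$ with $\abs{x_i}<4t$ have
$\sum x_i^2\ge E/2$.} By~\eqref{eq:scale},
\[
  \norm{p}{\tail xk}^p\ge(4t)^{p-2}\cdot32Dt^2\ge Dt^p.
\]
So $k\mu^p=\eta^p\eps Dt^p\le\eta^p\eps\norm{p}{\tail xk}^p$. If
$\eta^p\le p/2$ then $1+\eta^p\eps\le(1+\eps)^p$, and~\eqref{eq:lplp}
holds. This case cannot occur when $\eps=\eps_0$, because then $D=n$ and
the sum in question is less than $16nt^2\le E/4$.

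\emph{Case 3: neither of the above.} Every coordinate beyond the first
$2k$ is smaller than $\mu$. Those in $\supp(x')$ contribute at most
$2k\mu^2=2\eta^2\eps\beta^{2-p}Dt^2$ to $E$, which is at most $E/4$ if
$\eta^2\le\kappa$. Therefore the sets
\[
  Q_j=\{i\notin H: 4\cdot2^jt\le\abs{x_i}<8\cdot2^jt\},\qquad j\ge0,
\]
satisfy $\sum_j\norm{2}{x_{Q_j}}^2\ge E/4\ge16Dt^2$. Let $c=1-2^{-p/2}$,
so that $\sum_jc2^{-jp/2}=1$. Some $j$ has
$\norm{2}{x_{Q_j}}^2\ge16c2^{-jp/2}Dt^2$. Since $Q_j$ is non-empty, we
have $2^j\le\eta\beta$, so level $j$ exists. Moreover
$\abs{Q_j}\ge\frac c42^{-j(2+p/2)}D$, and so
\[
  \E\abs{Q_j\cap T_j}\ge\frac{\kappa c}{4}\,q2^{-jp}
  \ge\frac{\kappa c}{4\eta^p}.
\]
For small $\eta$, Chebyshev's inequality shows that $\abs{Q_j\cap T_j}$ is
at least half its mean with probability $1-\delta$. As
$Q_j\cap T_j\subseteq Q$, we then have
$\norm{p}{x_Q}^p\ge\frac{\kappa c}{8}qt^p$. Since $k\mu^p=\eta^pqt^p$, the
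right side of~\eqref{eq:balance} is at most $0$ for small $\eta$.

The total failure probability is at most $5\delta$.
\end{proof}

\subsection{$k$-sparse $\ell_1$ and $\ell_2$}

\begin{theorem}\label{thm:sparseupper}
For $\eps\in(0,1]$ there are $(1+\eps)$-approximate recovery schemes with
$k$-sparse output and failure probability $\delta$ that use $O(kL/\eps)$
measurements for $\ell_1/\ell_1$, and $O(kL/\eps+k/\eps^2)$ measurements
for $\ell_2/\ell_2$.
\end{theorem}
\begin{proof}
Let $s=\lceil k/\eps\rceil$. We may assume $2s\le n$. Find $x'$ by
Lemma~\ref{lem:coarse} with sparsity $2s$, and let $r=x-x'$. For the
analysis, put $t=s^{-1/p}\norm{p}{\tail xk}$. For both $p=1$ and $p=2$ we
have $\norm{2}{\tail{x}{2s}}^2\le st^2$, so $\norm{2}{r}^2\le C_0st^2$.
Compute $r^*$ by Lemma~\ref{lem:estimate} with $w=C_0s$ and $R=L$, using
at least $k/\eps^2$ rows if $p=2$. Let $x^*=x'+r^*$, and output $x^*_S$,
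where $S$ indexes the $k$ largest entries of $x^*$ in magnitude.

If $t=0$ the output is exact. Otherwise let $\zeta=x^*-x$ and
$U=S\cup[k]$. We have
$\E\sum_i\zeta_i^2\one_{\abs{\zeta_i}>t}\le nt^2e^{-L}\le kt^2$, so
$\norm{2}{\zeta_U}^2=O(kt^2)$ with probability $1-\delta$. Match each
$i\in[k]\setminus S$ to a distinct $j\in S\setminus[k]$. Each pair has
$\abs{x_i}\le\abs{x_j}+\abs{\zeta_i}+\abs{\zeta_j}$, and
\[
  \norm{p}{x^*_S-x}^p-\norm{p}{\tail xk}^p
  =\norm{p}{\zeta_S}^p+\sum_{(i,j)}(\abs{x_i}^p-\abs{x_j}^p).
\]
For $p=1$ this is at most
$2\norm{1}{\zeta_U}=O(kt)=O(\eps)\norm{1}{\tail xk}$.

For $p=2$, let $E=\norm{2}{\tail xk}^2$. By Cauchy--Schwarz, the right
side is at most
\[
  3\norm{2}{\zeta_U}^2+2\sum_{(i,j)}\abs{x_j}(\abs{\zeta_i}+\abs{\zeta_j})
  \le O(kt^2)+2\sqrt E\,\norm{2}{\zeta_{[k]}}
   +2\Big(k\sum_{j>k}x_j^2\zeta_j^2\Big)^{1/2}.
\]
The last two terms do not involve $S$. Each coordinate has
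$\E\zeta_i^2=O(\eps^2E/k)$, so both terms are $O(\eps E)$ with probability
$1-\delta$. Also $kt^2\le\eps E$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Lower bounds for non-sparse output}

We first define the noise and bound the information that passes through
it. Next we show that little of the noise can be recovered. The last
subsection combines the two.

\begin{definition}
A \emph{spike} is a uniformly random element of
$\{\pm e_1,\dots,\pm e_n\}$. For real $d>0$, let $Z^0,Z^1,\dots$ be
independent, each the sum of a $\mathrm{Poisson}(d)$ number of independent
spikes. We write $\cW(d)$ for the distribution of
\[
  W=\sum_{j\ge0}2^{-j}Z^j.
\]
\end{definition}

The sum of independent samples from $\cW(d)$ and $\cW(d')$ has
distribution $\cW(d+d')$. Put
\[
  \lambda=d/n,\qquad\Lambda=\log(1/\lambda).
\]
The variables $Z^j_i$ are i.i.d.\ copies of an integer $z$ that is the sum
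of a $\mathrm{Poisson}(\lambda)$ number of random signs. Thus, for
$\theta\ge0$,
\begin{equation}\label{eq:z}
  \E z^2=\lambda,\qquad \Pr[z=r]\le\frac{\lambda^{\abs r}}{\abs r!},
  \qquad \E e^{\theta\abs z}\le\exp(\lambda(e^\theta-1)).
\end{equation}
By subadditivity for $p\le1$, and by Jensen's inequality for $p\ge1$,
\begin{equation}\label{eq:Wp}
  \abs{W_i}^p\le2\sum_j2^{-jp/2}(Z^j_i)^2.
\end{equation}
In particular $\E\norm{p}{W}^p=O(d)$.

Our hard input is $x=BX+W$. Here $B$ is a positive integer, $X$ is the sum
of $k$ independent spikes, and $W\sim\cW(d)$ is independent of $X$. In the
next two subsections, $A\in\R^{m\times n}$ is any fixed matrix with
$m\ge1$.

\subsection{Lower bound for locating the signal}

The first lemma says that a measurement is worth one bit per layer. For
finitely supported layers it follows from~\cite{FH}. We give a direct
proof by smoothing; a similar argument on the line appears in~\cite{WT26}.

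\begin{lemma}\label{lem:layers}
For every $s\ge1$, $I(Z^0,\dots,Z^{s-1};AW)\le sm\log2$.
\end{lemma}
\begin{proof}
Write $W=\sum_{j<s}2^{-j}Z^j+2^{-s}W'$, where $W'\sim\cW(d)$ is
independent of the first $s$ layers. Let $G\sim N(0,\nu^2I_m)$ be
independent of everything else. The differential entropies below are
finite, because $W$ has finite variance. Adding independent noise cannot
decrease entropy, so
\[
  h(2^{-s}AW'+G)\ge h(2^{-s}AW'+2^{-s}G)=h(AW+G)-sm\log2.
\]
Therefore
\[
  I(Z^0,\dots,Z^{s-1};AW+G)=h(AW+G)-h(2^{-s}AW'+G)\le sm\log2.
\]
Let $\nu\to0$ and apply (I2).
\end{proof}

The next lemma takes the place of the Shannon--Hartley theorem.

\begin{lemma}\label{lem:capacity}
$I(X;A(BX+W))\le2m\,kB^2/d$.
\end{lemma}
\begin{proof}
We begin with one spike $\sigma$, independent of $W$. Let
$s=\lceil d\rceil$ and write $Z^0=V_1+\dots+V_s$, where the $V_a$ are
independent sums of $\mathrm{Poisson}(d/s)$ spikes. By (I1), symmetry and
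Lemma~\ref{lem:layers}, we have $I(V_1;AW)\le(m\log2)/s$. Let $K$ be the
number of spikes in $V_1$. Since $AW$ depends on $K$ only through $V_1$,
\begin{align*}
  I(V_1;AW)=I(K,V_1;AW)\ge I(V_1;AW\mid K)
  &\ge\Pr[K=1]\cdot I(\sigma;A(\sigma+W-V_1))\\
  &\ge\frac{d}{es}\,I(\sigma;A(\sigma+W)).
\end{align*}
The last step is data processing, as $V_1$ is independent of
$(\sigma,W-V_1)$. Since $e\log2<2$, we get
$I(\sigma;A(\sigma+W))\le2m/d$.

Now let $X=\sigma_1+\dots+\sigma_k$. The chain rule and data processing
give
\begin{equation}\label{eq:unit}
  I(X;A(X+W))\le\sum_{a=1}^kI(\sigma_a;A(\sigma_a+\dots+\sigma_k+W))
  \le2mk/d.
\end{equation}

Finally, write $W=W^{(1)}+\dots+W^{(B)}$ with independent
$W^{(a)}\sim\cW(d/B)$. The vectors $Y_a=A(X+W^{(a)})$ are independent
given $X$, and their sum is $A(BX+W)$. By (I1), and by~\eqref{eq:unit}
with $d/B$ in place of $d$,
\[
  I(X;A(BX+W))\le\sum_{a=1}^BI(X;Y_a)\le B\cdot\frac{2mk}{d/B}.\qedhere
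\]
\end{proof}

\begin{lemma}\label{lem:signal}
Suppose that $n/k$ exceeds a large absolute constant and that
$m\le dL/(320B^2)$. Let $v$ be any function of $A(BX+W)$. With probability
at least $0.9$, at least $k/4$ coordinates have $\abs{v_i-BX_i}\ge B/2$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the event that there are fewer than $k/4$ such
coordinates. We first bound its probability when $v$ is a fixed vector.
Let $V=\{i:\abs{v_i}\ge B/2\}$. If $\abs V>2k$ then $\mathcal E$ is
impossible, so assume $\abs V\le2k$.

Draw the spikes of $X$ in order. Call a spike \emph{stale} if it lands in
$V$ or on the position of an earlier spike. Given the earlier spikes, this
has probability at most $3k/n$. If fewer than $k/4$ spikes are stale, then
more than $k/2$ spikes lie alone at positions outside $V$, and
$\mathcal E$ fails. So for fixed $v$,
\[
  \Pr[\mathcal E]\le2^k(3k/n)^{k/4}\le e^{-kL/8}.
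\]
For the actual $v$, apply (I3) with $F=\frac{kL}{8}\one_{\mathcal E}$. By
Lemma~\ref{lem:capacity},
$\frac{kL}{8}\Pr[\mathcal E]\le\frac{kL}{160}+\log2\le\frac{kL}{80}$.
\end{proof}

\subsection{Lower bound for recovering the noise}

Define the \emph{gain} from using $y\in\R$ as an estimate of $w\in\R$ by
\[
  g(w,y)=\abs w^p-\abs{w-y}^p.
\]
We show that any estimate $u$ of $W$ computed from $AW$ has total gain
$O(m/\Lambda)$, and that it pays for each of its large entries. Throughout
this subsection we assume $\lambda\le\lambda_0$, for a small constant
$\lambda_0$ that depends only on $p$. Set
\[
  a=\frac{2p}{p+2},\qquad b=\frac{p^2}{p+2}.
\]
Then $a,b\in(0,1]$ and $a+b=p$. If $p<2$ then $2a>p$.

\begin{claim}\label{claim:gain}
For all $w,w',y\in\R$, we have
$\abs{g(w+w',y)-g(w,y)}\le4\abs y^a\abs{w'}^b$. For every fixed
$y\in[-1,1]$, we have $\E g(W_i,y)\le-c\abs y^{2a}$, where $c>0$ depends
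only on $p$.
\end{claim}
\begin{proof}
The first quantity is a mixed second difference of $\abs{\cdot}^p$, with
steps $w'$ and $-y$. Let $s\le s'$ be the magnitudes of the two steps. For
$p\le1$ the difference is at most $2s^p$. For $p>1$ it is at most
$4s(s')^{p-1}$, because the derivative of $\abs\cdot^p$ is
$(p-1)$-H\"older with constant at most $4$. Both bounds are at most
$4\abs y^a\abs{w'}^b$.

For $p=2$ we have $\E g(W_i,y)=-y^2$. For $p<2$ we use the identity
$\abs w^p=c_p\int_0^\infty(1-\cos\xi w)\,\xi^{-1-p}\,d\xi$, where $c_p>0$.
Since $W_i$ is symmetric, it gives
\[
  -\E g(W_i,y)=c_p\int_0^\infty\chi(\xi)\,\frac{1-\cos\xi y}{\xi^{1+p}}\,d\xi,
\]
where
\[
  \chi(\xi)=\E\cos\xi W_i
  =\exp\Big(-\lambda\sum_{j\ge0}(1-\cos2^{-j}\xi)\Big)>0.
\]
For $\xi\ge1$ the sum is at most $2\log_2\xi+3$, so
$\chi(\xi)\ge(e\xi)^{-3\lambda}$. Restricting the integral to
$1/\abs y\le\xi\le2/\abs y$ gives $-\E g(W_i,y)\ge c\abs y^{p+3\lambda}$.
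This is enough once $3\lambda_0\le2a-p$.
\end{proof}

We treat the small entries of $u$ one layer at a time.

\begin{lemma}\label{lem:small}
Let $u$ be any function of $AW$. With probability at least $0.95$,
\[
  \sum_{i:\abs{u_i}\le1}g(W_i,u_i)\le O(m/\Lambda).
\]
\end{lemma}
\begin{proof}
Since $g(w,0)=0$, we may set the other entries of $u$ to zero and assume
$u\in[-1,1]^n$. Let $W^{<j}=\sum_{l<j}2^{-l}Z^l$, and for fixed
$y\in[-1,1]$ define
\[
  \Delta_{ij}(y)=g(W_i^{<j+1},y)-g(W_i^{<j},y),\qquad
  \bar\Delta_j(y)=\E\Delta_{ij}(y).
\]
Claim~\ref{claim:gain} gives
$\abs{\Delta_{ij}(y)}\le4\abs y^a2^{-jb}\abs{Z^j_i}$. So the series
$g(W_i,y)=g(0,y)+\sum_j\Delta_{ij}(y)$ converges in mean, and almost
surely it converges for all $y$. Subtracting its expectation and using
Claim~\ref{claim:gain} again,
\begin{equation}\label{eq:telescope}
  g(W_i,y)\le-c\abs y^{2a}+\sum_j\big(\Delta_{ij}(y)-\bar\Delta_j(y)\big).
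\end{equation}

Let $\theta_j=2^{jb}\Lambda/8$, so that
$\abs{\theta_j\Delta_{ij}(y)}\le\abs y^a\cdot\Lambda\abs{Z^j_i}/2$. We use
the inequality $\log s\le s-1$, and the fact that
$e^{s'}-1-s'\le\alpha^2(e^s-1)$ whenever $\abs{s'}\le\alpha s$ with
$\alpha\in[0,1]$ and $s\ge0$. Together with~\eqref{eq:z}, they give
\[
  \log\E e^{\theta_j(\Delta_{ij}(y)-\bar\Delta_j(y))}
  \le\E\big[e^{\theta_j\Delta_{ij}(y)}-1-\theta_j\Delta_{ij}(y)\big]
  \le\abs y^{2a}\,\E\big[e^{\Lambda\abs z/2}-1\big]
  \le2\sqrt\lambda\,\abs y^{2a}.
\]
Define
\[
  F_j=\Big(\theta_j\sum_i\big(\Delta_{ij}(u_i)-\bar\Delta_j(u_i)\big)
   -2\sqrt\lambda\sum_i\abs{u_i}^{2a}\Big)_+ .
\]
This is a function of $(Z^0,\dots,Z^j)$ and $u$. If $u$ is replaced by any
fixed vector, then $\E e^{F_j}\le2$, because the coordinates are
independent. So for the actual $u$, (I3) and Lemma~\ref{lem:layers} give
$\E F_j\le(j+2)m\log2$.

For small $\lambda_0$ we have $2\sqrt\lambda\sum_j1/\theta_j\le c$.
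Summing~\eqref{eq:telescope} over $i$ then gives
$\sum_ig(W_i,u_i)\le\sum_jF_j/\theta_j$. The right side is non-negative
and has expectation $O(m/\Lambda)$, so Markov's inequality completes the
proof.
\end{proof}

The large entries of $u$ need another argument. For $p>1$, a bound on
information alone would let the decoder profit from the rare coordinates
where many spikes collide. We rule this out by linearity: a value $r$
shifts the sketch by $r$ equal steps, and we can apply the triangle
inequality for Hellinger distance, as in~\cite{BJKS04}.

\begin{lemma}\label{lem:large}
Let $u$ be any function of $AW$, and let $U=\{i:\abs{u_i}>1\}$. With
probability at least $0.95$,
\[
  \sum_{i\in U}g(W_i,u_i)\le O(m/\Lambda)-\tfrac14\norm{p}{u_U}^p.
\]
\end{lemma}
\begin{proof}
Let $Y=AW$. Fix $i$ and $j$, and put $z=Z^j_i$ and $I_{ij}=I(z;Y)$. We
first show that
\begin{equation}\label{eq:posterior}
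  \E[z^2\mid Y]\le3\sqrt\lambda+R_{ij}(Y),
  \quad\text{where } R_{ij}\ge0 \text{ and }\E R_{ij}=O(I_{ij}/\Lambda).
\end{equation}
Let $\pi_r=\Pr[z=r]$. Let $P$ be the law of $Y$, let $P_r$ be its law
given $z=r$, and let $f_r=dP_r/dP$. Then
\[
  \E[z^2\mid Y]=\sum_rr^2\pi_rf_r(Y),\qquad
  I_{ij}=\sum_r\pi_r\mathrm{KL}(P_r\|P).
\]

Consider first $r=\pm1$. We have
$f_r\le\lambda^{-1/2}+f_r\one_{f_r>\lambda^{-1/2}}$. Since
$f\log f-f+1\ge0$ for all $f\ge0$,
\[
  \mathrm{KL}(P_r\|P)=\E[f_r\log f_r-f_r+1]
  \ge(\Lambda/2-1)\,\E[f_r\one_{f_r>\lambda^{-1/2}}].
\]
As $\pi_1+\pi_{-1}\le\lambda$, these two values of $r$ contribute at most
$\sqrt\lambda$ plus a non-negative term of mean $O(I_{ij}/\Lambda)$.

Now consider $\abs r\ge2$. Since $\pi_0,\pi_1\ge\lambda/4$, (I4) shows
that $\Hel(P_0,P)$ and $\Hel(P_1,P)$ are at most $2\sqrt{I_{ij}/\lambda}$.
The law $P_r$ is the translate of $P_0$ by $r2^{-j}Ae_i$, so
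$\Hel(P_r,P_{r+1})$ does not depend on $r$. Hence
\[
  \Hel(P_r,P)\le\abs r\Hel(P_0,P_1)+\Hel(P_0,P)
  \le6\abs r\sqrt{I_{ij}/\lambda}.
\]
We have $f_r\le2+2(\sqrt{f_r}-1)^2$ and
$\E(\sqrt{f_r}-1)^2=\Hel(P_r,P)^2$. By~\eqref{eq:z}, these values of $r$
contribute at most $2\lambda$ plus a non-negative term of mean at most
\[
  \frac{72I_{ij}}{\lambda}\sum_{\abs r\ge2}r^4\frac{\lambda^{\abs r}}{\abs r!}
  =O(\lambda I_{ij})=O(I_{ij}/\Lambda).
\]
This proves~\eqref{eq:posterior}.

By (I1) and Lemma~\ref{lem:layers}, $\sum_iI_{ij}\le(j+1)m\log2$. So
$R=2\sum_{i,j}2^{-jp/2}R_{ij}$ has mean $O(m/\Lambda)$. The set $U$ is
determined by $Y$, so~\eqref{eq:Wp} and~\eqref{eq:posterior} give
\[
  \E\big[\norm{p}{W_U}^p\mid Y\big]\le O(\sqrt\lambda)\abs U+R.
\]
Apply Markov's inequality to $\norm{p}{W_U}^p$ given $Y$, and then to $R$.
For small $\lambda_0$, we get
$\norm{p}{W_U}^p\le\abs U/8+O(m/\Lambda)$ with probability $0.95$. The
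lemma follows, since $g(w,y)\le2\abs w^p-\abs y^p/2$ and
$\abs U\le\norm{p}{u_U}^p$.
\end{proof}

\subsection{Lower bound for sparse recovery}

\begin{theorem}\label{thm:lower}
For $\eps\in[0,1]$, every $(1+\eps)$-approximate $\ell_p/\ell_p$ recovery
scheme with failure probability at most $1/3$ has $m=\Omega(M)$.
\end{theorem}
\begin{proof}
For any input distribution, we can fix the randomness of the scheme so
that it succeeds with probability $2/3$ over the input. First let $x$ be
Gaussian on the first $k$ coordinates and zero elsewhere. It must be
recovered exactly, which has probability $0$ if $m<k$. So $m\ge k$. This
proves the theorem when $n/k=O(1)$, and we assume from now on that $n/k$
is large. We may also assume $\eps\ge\eps_0$, because a scheme for a
smaller $\eps$ is a scheme for $\eps_0$.

Take $x=BX+W$ with $B=\lceil3\beta\rceil\le4\beta$ and $d=c_1D$, for a
small constant $c_1\le\min(\lambda_0,1/e)$. By Lemma~\ref{lem:param}(b),
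$\lambda\le\lambda_0$ and $\Lambda\ge J$. If $m>dL/(320B^2)$, then
$m=\Omega(DL/\beta^2)=\Omega(M)$ and we are done. So assume that
Lemma~\ref{lem:signal} applies.

Let $u=\hat x-BX$. For each fixed value of $X$, the vector $u$ is a
function of $AW$, and $W$ is independent of $X$. So
Lemmas~\ref{lem:small} and~\ref{lem:large} apply to $u$. By~\eqref{eq:Wp}
we also have $\norm{p}{W}^p\le Cd$ with probability $0.9$, where $C$
depends only on $p$. The failure probabilities of the scheme, of this
bound, and of the three lemmas add up to at most $1/3+0.3<1$. Consider an
outcome in which none of them fails.

Since $BX$ is $k$-sparse and $\hat x-x=u-W$, the recovery guarantee gives
$\norm{p}{W-u}^p\le(1+3\eps)\norm{p}{W}^p$. Thus
\[
  \sum_ig(W_i,u_i)\ge-3\eps Cd=-3Cc_1q.
\]
By Lemma~\ref{lem:signal}, at least $k/4$ entries of $u$ have magnitude at
least $B/2>\beta\ge1$. Lemmas~\ref{lem:small} and~\ref{lem:large} then
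give
\[
  \sum_ig(W_i,u_i)\le O(m/\Lambda)-\frac{k\beta^p}{16}
  =O(m/\Lambda)-\frac q{16}.
\]
For $c_1\le1/(96C)$ we conclude that $m=\Omega(q\Lambda)=\Omega(M)$.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove
Theorem~\ref{thm:main}.

\section{Lower bounds for $k$-sparse output}

A $k$-sparse output cannot recover much of the noise, so
Lemma~\ref{lem:signal} and a tail bound are enough. Let $\lambda\le1/e$.
By~\eqref{eq:z} and convexity,
\begin{equation}\label{eq:tail}
  \E e^{\Lambda\abs{W_i}}
  \le\exp\Big(\lambda\sum_j(e^{2^{-j}\Lambda}-1)\Big)
  \le\exp\big(2\lambda(e^\Lambda-1)\big)\le e^2.
\end{equation}
We also have $\E\norm{1}{W}\le2d$.

\begin{theorem}\label{thm:sparselower}
Fix $\gamma\in(0,1)$, and let $(k/n)^{1-\gamma}\le\eps\le1$. Every
$(1+\eps)$-approximate $\ell_1/\ell_1$ recovery scheme with $k$-sparse
output and failure probability at most $1/3$ has $m=\Omega(kL/\eps)$.
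\end{theorem}
\begin{proof}
If $n/k=O(1)$, the bound $m\ge k$ suffices. Otherwise take $x=BX+W$ with
$d=k/\eps$ and a constant $B$ chosen below, and fix the randomness of the
scheme. Then $\lambda\le(k/n)^\gamma\le1/e$. Put $s=1/\gamma$.
By~\eqref{eq:tail},
\[
  \E\sum_i(\abs{W_i}-s)_+\le ne^2\lambda^s\le e^2k.
\]
So with probability at least $2/3-0.2$, recovery succeeds,
$\norm{1}{W}\le20d$, and $\sum_i(\abs{W_i}-s)_+\le74k$. The vector
$u=\hat x-BX$ is $2k$-sparse. On this event,
\[
  20k\ge\eps\norm{1}{W}\ge\norm{1}{W-u}-\norm{1}{W}
  \ge\norm{1}{u}-2\norm{1}{W_{\supp(u)}}
  \ge\norm{1}{u}-(4s+148)k.
\]
If $m\le dL/(320B^2)$, then Lemma~\ref{lem:signal} gives
$\norm{1}{u}\ge kB/8$ with probability $0.9$. For $B>8(4s+168)$ this is a
contradiction.
\end{proof}

This matches Theorem~\ref{thm:sparseupper} in $\ell_1$. In $\ell_2$, Price
and Woodruff~\cite[Theorem~7.2 and Section~7.1]{PW11} show that $k$-sparse
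output requires $\Omega(k/\eps^2)$ measurements when $\delta$ is a small
constant and $n\ge k/(\delta\eps^2)$. Theorem~\ref{thm:lower} supplies the
term $kL/\eps$ for $\eps\ge\eps_0$. For smaller $\eps$ we have
$L\eps=O(1)$, so that term is $O(k/\eps^2)$. Hence
Theorem~\ref{thm:sparseupper} is also tight in $\ell_2$ under these
conditions on $\delta$ and $n$.

\section{Lower bounds for approximating $\ell_p$ balls}\label{sec:balls}

The following bound matches the upper bound of~\cite{KW24}, as conjectured
in~\cite{KW26}.

\begin{theorem}
Fix $1\le p<2$, $p<p'\le\infty$ and $\alpha\in(0,1)$. Let $n$ be
sufficiently large and $1\le m\le n^\alpha$. Every randomized scheme with
$m$ non-adaptive linear measurements has
\[
  \sup_{\norm{p}{x}\le1}\E\norm{p'}{\hat x-x}
  =\Omega\Big(\min\Big\{1,\Big(\frac{\log n}{m}\Big)^{1/p-1/p'}\Big\}\Big).
\]
\end{theorem}
\begin{proof}
Let $s=\max(20,4/(1-\alpha))$ and $B=\lceil8(s+1)\rceil$. Take $x=BX+W$
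with
\[
  d=k=\Big\lceil\frac{640B^2m}{(1-\alpha)\log n}\Big\rceil.
\]
For large $n$ we have $\lambda=k/n\le n^{-(1-\alpha)/2}$. Hence
$L\ge\frac{1-\alpha}{2}\log n$, and Lemma~\ref{lem:signal} applies.
By~\eqref{eq:tail},
$\Pr[\norm{\infty}{W}>s]\le ne^2\lambda^s\le0.1$. Also
$\E\norm{2}{X}^2=k$. So for any function $v$ of $Ax$, with probability at
least $0.6$,
\[
  \norm{\infty}{W}\le s,\qquad \norm{1}{W}\le20k,\qquad
  \norm{p}{X}^p\le\norm{2}{X}^2\le10k,\qquad
  \norm{p'}{v-BX}\ge\tfrac B8k^{1/p'}.
\]
The first two bounds imply $\norm{r}{W}\le sk^{1/r}$ for every
$r\in[1,\infty]$. On this event, therefore, $\norm{p'}{v-x}\ge k^{1/p'}$
and $\norm{p}{x}\le Ck^{1/p}$, where $C=10B+s$.

Run the scheme on $x/(Ck^{1/p})$. For every choice of its randomness, with
probability at least $0.6$ the input lies in the unit ball and the error
is at least $k^{1/p'-1/p}/C$. By averaging, some input in the unit ball
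has expected error $\Omega(k^{1/p'-1/p})$, which is the claimed bound.
\end{proof}

\end{document}
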